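# The Runge–Gross theorem: proofs for molecules and a smooth counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Runge–Gross theorem for time-analytic potentials on $\mathbb R^3$, with point nuclei and Coulomb repulsion, for every finite-energy initial state whose density is positive almost everywhere. We also prove uniqueness for molecules when the potentials are only measurable in time, provided the charges generating their difference lie in a compact set on which the density is positive. Finally, we show that the theorem is false for general smooth potentials. For two non-interacting fermions, a continuum of smooth bounded potentials produce the same density from the same smooth initial state.

## 1. Introduction

### 1.1 Setting

On $L^2(\mathbb R^{3N})$ let $H_0=-\Delta+U$, where
$$U=-\sum_{j=1}^N\sum_{k=1}^M\frac{Z_k}{|x_j-R_k|}+\lambda\sum_{j<l}\frac1{|x_j-x_l|}+U_1 .$$
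Here $Z_k,\lambda\in\mathbb R$, and $U_1$ is real, bounded and Lipschitz. Wave functions may carry spin and obey any statistics.

Write $\hat f=\sum_jf(x_j)$. Let $[G]_j(x)$ be the integral of $G$ over all variables except $x_j=x$. The density, current and kinetic energy density of $\Psi$ are
$$\rho=\sum_j[|\Psi|^2]_j,\qquad J=\sum_j[\operatorname{Im}\bar\Psi\nabla_j\Psi]_j,\qquad \tau=\sum_j[|\nabla_j\Psi|^2]_j .$$

Let $\mathcal V_k$ be the set of real measurable $V$ on $[0,T]\times\mathbb R^3$ such that $|V|\le C(1+|x|)$ and $\sup_t\|\partial_x^\alpha V(t)\|_\infty<\infty$ for $1\le|\alpha|\le k$. Dipole fields are allowed. For $V_1,V_2\in\mathcal V_1$, let $\Psi_1,\Psi_2$ solve
$$i\partial_t\Psi_a=(H_0+\hat V_a(t))\Psi_a,\qquad\Psi_a(0)=\Psi_0,\qquad\|\Psi_0\|=1,\tag{1.1}$$
and put $W=V_2-V_1$. The Runge–Gross question [1] is whether $\rho_1=\rho_2$ forces $W$ to depend on $t$ alone.

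### 1.2 Previous results

Fournais, Lampart, Lewin and Østergaard Sørensen [2, Theorem 3] proved uniqueness when all potentials are smooth with bounded derivatives, $\Psi_0\in\bigcap_kH^k$, $\rho(0)>0$ almost everywhere, and $W$ is analytic in $t$. For Coulomb repulsion without point nuclei, and $\Psi_0\in D(H_0^4)$, they obtained $\rho(0)\nabla\partial_t^\ell W(0)=0$ only for $\ell\le3$, or $\ell\le4$ for antisymmetric states [2, Theorem 7]. Yang, Maitra and Burke [3] had argued, at a physical level of rigor, that the theorem survives cusps.

Lauritsen, Lewin and Oldenburg recently proved short-time existence and uniqueness of the potential, with Coulomb repulsion and without time-analyticity. They treated first space-analytic data [4], and then potentials in $C_tH^2$ and densities in $C_tH^4\cap C^1_tH^2\cap C^2_tL^2$ [5]. Both theorems are on the torus, require $\rho\ge c>0$, and exclude point nuclei. The extension to point nuclei is listed as open in [4].

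Non-uniqueness is known for lattice models, such as the Hubbard dimer [6]. I know of no earlier counterexample with smooth bounded potentials in the continuum.

### 1.3 New results

In Theorems 1 and 2 we assume that $\rho_1=\rho_2=:\rho$ on $[0,T]$.

**Theorem 1 (all orders, with point nuclei).** *Let $V_1,V_2\in\mathcal V_1$, $\Psi_0\in H^1$, and $\rho(0)>0$ almost everywhere. Suppose that for some $k\geq 0$ and Lipschitz functions $w_0,\dots,w_k$,*
$$\Big\|\nabla W(t)-\sum_{\ell=0}^kt^\ell\nabla w_\ell\Big\|_\infty=o(t^k)\qquad(t\downarrow0).$$
*Then every $w_\ell$ is constant. In particular, if $W(\cdot,x)$ is real-analytic on $[0,T]$ for each $x$ and $\partial_t^\ell W\in\mathcal V_1$ for all $\ell$, then $W$ depends on $t$ alone.*

When $U_1=0$, every eigenfunction of $H_0$ is an admissible $\Psi_0$, because it is real-analytic on the connected complement of the collision set.

Next let $\mathfrak D=\{\Psi\in H^2:H_0\Psi\in H^1\}$. This space contains all eigenfunctions of $H_0$.

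**Theorem 2 (no regularity in time).** *In each of the following cases, $W$ depends on $t$ alone.*

*(a) $V_1,V_2\in\mathcal V_1$, $\Psi_0\in H^1$, $\rho>0$ almost everywhere, and $\tau_1+\tau_2\le\kappa(t)\rho$ for some $\kappa\in L^1(0,T)$.*

*(b) $V_1,V_2\in\mathcal V_3$, $\Psi_0\in\mathfrak D$, and there is a nonempty compact $K\subset\mathbb R^3$ such that $\Delta W(t)=0$ outside $K$ and $\rho>0$ on $[0,T]\times K$.*

*(c) Space is a flat three-dimensional torus, the Coulomb potentials are periodic, $V_1,V_2\in\mathcal V_3$, $\Psi_0\in\mathfrak D$, and $\rho>0$ everywhere.*

Case (b) covers every $W\in\mathcal V_3$ supported in $K$, and also fields generated by charges in $K$ plus a uniform laser field. There $\rho$ is continuous. So if $\rho(0)>0$ on $K$, uniqueness holds until $\rho$ first vanishes somewhere in $K$.

**Theorem 3 (counterexample).** *Let $N=2$ and $U=0$. There are $T>0$, a Slater determinant $\Psi_0\in\bigcap_kH^k(\mathbb R^6)$, and a continuum of real potentials on $[-T,T]\times\mathbb R^3$, including the zero potential, with the following properties.*

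1. *Each potential is $C^\infty$, is bounded with all its derivatives, and vanishes for $t\le0$.*
2. *No two of them differ by a function of $t$ alone.*
3. *The solutions with $\Psi(0)=\Psi_0$ all have the same density.*
4. *This density is positive except on $\{t=0,\ x^{(1)}=0\}$.*

*The same holds in one space dimension, where the density vanishes at a single point of space-time.*

Started at $t=0$, the example satisfies every hypothesis of [2, Theorem 3] except analyticity, which therefore cannot be dropped. Started at $t=-T$, it has an everywhere positive initial density. Since the particles do not interact, it also shows that the time-dependent Kohn–Sham potential need not be unique.

**Scope.** We do not address existence of the potential, which is the main subject of [4, 5]. The nuclei are the same in both evolutions. Theorem 3 makes no claim about interacting particles.

**Methods.** For Theorems 1 and 2 we compare $\Psi_1$ in $L^2$ with a gauge transform of $\Psi_2$. In Theorem 2 the gauge solves a heat equation. This is akin to Tao's caloric gauge [7] and to the phase viscosity used for existence in [5].

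For Theorem 3 we apply a Hasimoto-type transformation [8] to a two-component wave function of prescribed density (compare [9]). We then turn a linear instability in rescaled variables into non-uniqueness, following a strategy from fluid mechanics [10].

## 2. The forward problem

A solution of (1.1) means a weakly continuous, bounded $H^1$-valued function that solves it in distributions. Hardy's inequality gives $U\Psi_a\in L^\infty_tL^2$, so $\partial_t\Psi_a\in L^\infty_tH^{-1}_{\rm loc}$. The product rule then gives
$$\partial_t(\bar\Psi_1\Psi_2)=i\operatorname{div}(\bar\Psi_1\nabla\Psi_2-\Psi_2\nabla\bar\Psi_1)-i\hat W\bar\Psi_1\Psi_2 .\tag{2.1}$$
Taking the two solutions equal yields $\partial_t\rho+2\operatorname{div}J=0$ and conservation of the norm. Hence solutions are unique and strongly continuous in $L^2$.

Fix $L=H_0+C\ge1$. By Hardy's inequality and the Kato–Rellich theorem, $D(L)=H^2$ and $D(L^{1/2})=H^1$. Thus $\mathfrak D=D(L^{3/2})$, and we give it the norm $\|L\Psi\|_{H^1}$.

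**Lemma 4.** *If $V\in\mathcal V_1$ and $\Psi_0\in H^1$, the solution exists. If $V\in\mathcal V_3$ and $\Psi_0\in\mathfrak D$, it is bounded in $\mathfrak D$, $\rho$ is jointly continuous, and $\rho+\tau$ is bounded on $[0,T]\times\mathbb R^3$.*

*Proof.* First let $V$ be bounded. Then $\hat V$ is bounded on $H^1$, and the Dyson series converges there. In the interaction picture one finds
$$\frac d{dt}\|L^{1/2}\Psi\|^2=2\operatorname{Im}\int\overline{\nabla\Psi}\cdot(\nabla\hat V)\Psi .$$
So the $H^1$ bound on the propagator depends on $V$ only through $\|\nabla V\|_\infty$.

If also $V\in\mathcal V_3$, then $[L,\hat V]=-2\nabla\hat V\cdot\nabla-\Delta\hat V$ maps $H^2$ to $H^1$. Hence the Dyson series converges in $\mathfrak D$, and
$$i\partial_tL\Psi=(H_0+\hat V)L\Psi+[L,\hat V]\Psi .$$
Duhamel's formula and Gronwall's lemma bound $\|L\Psi\|_{H^1}$ using only the derivatives of $V$ of orders 1 to 3.

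For general $V$, apply this to $\chi(x/R)V$ with a smooth cutoff $\chi$. The relevant derivatives are bounded uniformly in $R\ge1$, and a weak limit as $R\to\infty$ is the required solution.

For $s>3/2$ we have $H^s(\mathbb R^{3N})\subset C_b(\mathbb R^3_{x_j};L^2)$. By interpolation $\Psi\in C_tH^{7/4}$, so $\rho$ is bounded and continuous.

To bound $\tau$ we factor out the cusps, as in [11]. Let $\varphi\in C_c^\infty([0,\infty))$ equal $r$ near $0$, and put
$$F=-\sum_{j,k}\frac{Z_k}2\varphi(|x_j-R_k|)+\frac\lambda4\sum_{j<l}\varphi(|x_j-x_l|).$$
The functions $e^{\pm F}$ and $\Delta F-U$ are bounded and Lipschitz. Also $\nabla F$ is bounded, and $|\nabla^2F|$ is bounded by a sum of Coulomb terms. By Hardy's inequality, multiplication by $\nabla F$ is therefore bounded on $H^1$. Hence $\Xi=e^{-F}\Psi\in H^2$, and
$$-\Delta\Xi=e^{-F}H_0\Psi+2\nabla F\cdot\nabla\Xi+(|\nabla F|^2+\Delta F-U)\Xi\in H^1 .$$
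So $\|\Xi\|_{H^3}\le C\|L\Psi\|_{H^1}$. Since $|\nabla\Psi|\le C(|\Xi|+|\nabla\Xi|)$, the embedding above bounds $\tau$. ∎

## 3. Two identities, and the proof of Theorem 1

Assume $\rho_1=\rho_2=\rho$. Let $\vartheta(t,x)$ be real and locally Lipschitz, with $\vartheta(0)=0$, and suppose that
$$A=\nabla\vartheta\qquad\text{and}\qquad g=\partial_t\vartheta-W$$
are bounded. Define
$$\Phi=e^{i\hat\vartheta}\Psi_2,\qquad u=\Phi-\Psi_1,\qquad \mathcal E(t)=\|u\|^2,\qquad n=\sum_j[\operatorname{Im}\bar\Psi_1\Phi]_j,$$
$$\mathcal C(f)=\int\nabla\hat f\cdot\bar u\,\nabla(\Phi+\Psi_1),\qquad\mathcal T=\tau_1+\tau_2+\rho .$$

**Lemma 5.** *For almost every $t$, and all real $f$ with $\nabla f$ and $\Delta f$ bounded,*
$$\mathcal E'=2\int(g-|A|^2)\,n+2\operatorname{Re}\mathcal C(\vartheta),\tag{3.1}$$
$$\int\rho A\cdot\nabla f+\int n\,\Delta f=\operatorname{Im}\mathcal C(f).\tag{3.2}$$
*Moreover $\|n\|_1\le N\sqrt{\mathcal E}$ and, with $C$ depending only on $N$ and $\|A\|_\infty$,*
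$$|\mathcal C(f)|\le C\Big(\mathcal E\int\mathcal T|\nabla f|^2\Big)^{1/2},\qquad\int|A|^2|n|\le C\Big(\mathcal E\int\rho|A|^2\Big)^{1/2}.\tag{3.3}$$

*Proof.* Put $Y=\bar\Psi_1\nabla\Phi-\bar\Phi\nabla\Psi_1$. Multiplying (2.1) by $e^{i\hat\vartheta}$ and integrating gives
$$\frac d{dt}\langle\Psi_1,\Phi\rangle=i\int(\hat g-|\nabla\hat\vartheta|^2)\bar\Psi_1\Phi+\int\nabla\hat\vartheta\cdot(\bar\Psi_1\nabla\Phi-\Phi\nabla\bar\Psi_1).$$
So $\mathcal E=2-2\operatorname{Re}\langle\Psi_1,\Phi\rangle$ is Lipschitz, and
$$\mathcal E'=2\int(g-|A|^2)n-2\int\nabla\hat\vartheta\cdot\operatorname{Re}Y .$$
On the other hand,
$$\bar u\,\nabla(\Phi+\Psi_1)=\bar\Phi\nabla\Phi-\bar\Psi_1\nabla\Psi_1-Y.\tag{3.4}$$

The real part of (3.4) is $\frac12\nabla(|\Psi_2|^2-|\Psi_1|^2)-\operatorname{Re}Y$. Integrated against $\nabla\hat\vartheta$, the first term gives $\frac12\int A\cdot\nabla(\rho_2-\rho_1)=0$. This proves (3.1).

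For the imaginary part, note that $\operatorname{Im}Y=\nabla\operatorname{Im}(\bar\Psi_1\Phi)$ and that the current of $\Phi$ is $J_2+\rho A$. Thus
$$\operatorname{Im}\mathcal C(f)=\int\nabla f\cdot(J_2-J_1+\rho A-\nabla n).$$
For almost every $t$, the field $J_2-J_1$ is integrable and divergence-free. Testing it with $\chi(x/R)f$ and letting $R\to\infty$ shows that it contributes zero. Since $n\in W^{1,1}$, (3.2) follows.

The bounds follow from the Cauchy–Schwarz inequality, together with $\operatorname{Im}\bar\Psi_1\Phi=\operatorname{Im}\bar\Psi_1u$ and $|\nabla_j\Phi|\le|\nabla_j\Psi_2|+\|A\|_\infty|\Psi_2|$. ∎

**Proof of Theorem 1.** Take $\vartheta=\int_0^tW$, so that $g=0$. Since $\mathcal T$ is bounded in $L^1$, (3.1) and (3.3) give $\mathcal E'\le C\|A(t)\|_\infty\sqrt{\mathcal E}$. Hence $\sqrt{\mathcal E(t)}\le C\int_0^t\|A(s)\|_\infty ds$, and (3.2) yields
$$\Big|\int\rho(t)A(t)\cdot\nabla f\Big|\le C_f\int_0^t\|A(s)\|_\infty\,ds\qquad\text{for a.e. }t.\tag{3.5}$$

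Suppose $\ell\le k$ is the least index for which $w_\ell$ is not constant. Then, uniformly in $x$,
$$A(t)=\frac{t^{\ell+1}}{\ell+1}\nabla w_\ell+o(t^{\ell+1}),$$
and the right side of (3.5) is $O(t^{\ell+2})$. Divide by $t^{\ell+1}$ and let $t\to0$. Since $\rho(t)\to\rho(0)$ in $L^1$, we get $\int\rho(0)\nabla w_\ell\cdot\nabla f=0$.

Taking for $f$ the mollifications of $w_\ell$ gives $\int\rho(0)|\nabla w_\ell|^2=0$, a contradiction.

In the analytic case, Taylor's formula supplies the hypothesis for every $k$. So all Taylor coefficients of $t\mapsto W(t,x)-W(t,0)$ vanish at $0$, and this function is zero. ∎

## 4. Proof of Theorem 2

Now take
$$\vartheta(t)=\int_0^te^{(t-s)\Delta}W(s)\,ds .$$
Then $A$ is bounded, $\|\nabla^2\vartheta(t)\|_\infty\le C\sqrt t$, and $g=\Delta\vartheta$. Insert (3.2) with $f=\vartheta$ into (3.1), and use (3.3):
$$\mathcal E'+2\int\rho|A|^2=2(\operatorname{Re}+\operatorname{Im})\,\mathcal C(\vartheta)-2\int|A|^2n\le C\Big(\mathcal E\int\mathcal T|A|^2\Big)^{1/2}.\tag{4.1}$$
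Since $\nabla W=(\partial_t-\Delta)A$, it suffices to prove $A=0$.

**Case (a).** By (4.1), $\mathcal E'+\int\rho|A|^2\le C(1+\kappa)\mathcal E$. Since $\mathcal E(0)=0$, Gronwall's lemma gives $\mathcal E=0$, and then $\rho A=0$.

**Case (c).** Near its singularity, the periodic Coulomb potential is $1/|x|$ plus a smooth function. So Lemmas 4 and 5 and case (a) hold on the torus with the same proofs, taking $\varphi$ of small support. By Lemma 4, $\tau_1+\tau_2$ is bounded and $\rho$ has a positive minimum. Thus (a) applies.

**Case (b).** Choose a bounded open $\Omega\supset K$ with $\rho\ge c>0$ on $[0,T]\times\Omega$, and put $a(t)=\|A(t)\|_{L^2(\Omega)}$. We claim that
$$\|A(t)\|_{L^\infty(\Omega^c)}\le C\Big(a(t)+\int_0^ta\Big).\tag{4.2}$$

Choose $\chi_0,\chi_1\in C_c^\infty(\Omega)$ with $\chi_0=1$ near $K$ and $\chi_1=1$ near $\operatorname{supp}\chi_0$. The bounded function $\omega=\operatorname{div}A$ vanishes at $t=0$ and solves the heat equation outside $K$. Therefore
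$$(\partial_t-\Delta)\big((1-\chi_0)\omega\big)=(2\nabla\chi_0\cdot\nabla+\Delta\chi_0)\operatorname{div}A .$$
Apply Duhamel's formula and move the derivatives from $A$ onto the heat kernel. The supports of $1-\chi_1$ and $\chi_0$ are a positive distance apart, so
$$|(1-\chi_1)\omega(t,x)|\le Ce^{-|x|}\int_0^ta .$$

Let $\Delta^{-1}$ denote convolution with $-1/(4\pi|x|)$. Write $\nabla\Delta^{-1}\omega=B_1+B_2$, where
$$B_1=\nabla\Delta^{-1}\big(\operatorname{div}(\chi_1A)-\nabla\chi_1\cdot A\big),\qquad B_2=\nabla\Delta^{-1}\big((1-\chi_1)\omega\big).$$
We have $\|B_2\|_\infty\le C\int_0^ta$. The operator $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^2$, and the kernel of $\nabla\Delta^{-1}$ is locally integrable. Both kernels are bounded away from the diagonal. Hence
$$\|B_1\|_{L^2(\Omega)}+\|B_1\|_{L^\infty(\Omega^c)}\le Ca .$$
The field $A-B_1-B_2$ is bounded, curl-free and divergence-free, so it is constant in $x$ by Liouville's theorem. Its $L^2(\Omega)$ norm is at most $C(a+\int_0^ta)$. This proves (4.2).

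By Lemma 4, $\mathcal T$ is bounded in $L^1\cap L^\infty$. So (4.2) gives $\int\mathcal T|A|^2\le C(a+\int_0^ta)^2$. Integrating (4.1), we obtain
$$\mathcal E(t)+2c\int_0^ta^2\le C\Big(\int_0^t\mathcal E\Big)^{1/2}\Big(\int_0^ta^2\Big)^{1/2}\le c\int_0^ta^2+C'\int_0^t\mathcal E .$$
Gronwall's lemma gives $\mathcal E=0$ and $a=0$. Then $A=0$ by (4.2). ∎

## 5. Proof of Theorem 3

Notation in this section is independent of the preceding ones. Until the last step $x\in\mathbb R$, and $\langle x\rangle=(1+x^2)^{1/2}$.

We choose a free solution whose density behaves like $t^2+x^2$ near the origin. The equation governing all solutions with this density has an instability of rate $\sigma/t^2$. It produces other solutions that branch off at $t=0$ with size $O(e^{-\gamma/t})$.

### 5.1 The reference solution

Let $\phi=(\phi_1,\phi_2)$ solve $i\phi_t=-\phi_{xx}$ with
$$\phi_1(0,x)=\frac x{1+x^2},\qquad\phi_2(0,x)=\frac i2x^2e^{-\alpha x^2}.$$
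Choose $\alpha>0$ so that the two $L^2$ norms agree. At all times $\phi_1$ is odd, and $\phi_2$ is even and Schwartz. Put $\rho=|\phi|^2$ and $r=(t^2+x^2)^{1/2}$. We claim that, for small $|t|$ and $r>0$,
$$|\phi|\asymp r\langle x\rangle^{-2},\qquad|\partial_x^l\phi|\le C_l\,r^{-l}|\phi| .\tag{5.1}$$

The identity $xe^{it\partial^2}=e^{it\partial^2}(x-2it\partial)$ shows that $x^j\partial^l\phi_1$ is bounded in $H^1$ for $j\le l$ and $|t|\le1$. Hence $|\partial^l\phi_1|\le C_l\langle x\rangle^{-l}$. Integrating the equation in time gives
$$|\partial^l(\phi_1(t)-\phi_1(0))|\le C_l|t|\langle x\rangle^{-l-2}.$$
By oddness, it follows that $|\phi_1(t)-\phi_1(0)|\le C|t||\phi_1(0)|$. So $|\phi_1|\asymp|x|\langle x\rangle^{-2}$ and $|\partial^l\phi_1|\le C_l\langle x\rangle^{-l-1}$. Finally, $\phi_2=-t+O(t^2+x^2)$. These facts give (5.1). They also give
$$t^{-1}\phi(t,ty)\to(y,-1)\quad\text{in }C^\infty_{\rm loc}(\mathbb R_y)\text{ as }t\downarrow0.\tag{5.2}$$

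### 5.2 An equation for solutions with the same density

For $v\in\mathbb C^2$ put $v^\perp=(-\bar v_2,\bar v_1)$. This map is antilinear, commutes with $SU(2)$, and satisfies $v^{\perp\perp}=-v$. The vector $v^\perp$ is orthogonal to $v$ and has the same length.

Given smooth complex $m,q$ and real $V$ on $(0,T]\times\mathbb R$, set
$$b=\operatorname{Re}m,\qquad M=i(m_x+m^2-|q|^2-V),\qquad R=i(q_x+2bq).$$
Consider the real-linear system
$$\psi_x=m\psi+q\psi^\perp,\qquad\psi_t=M\psi+R\psi^\perp.\tag{5.3}$$
The first equation implies $\psi_{xx}=(m_x+m^2-|q|^2)\psi+(q_x+2bq)\psi^\perp$. Given the first equation, the second is therefore exactly $i\psi_t=-\psi_{xx}+V\psi$.

Equating the coefficients of $\psi$ and $\psi^\perp$ in $\psi_{xt}=\psi_{tx}$ gives
$$m_t=M_x+q\bar R-\bar qR,\qquad q_t=R_x+(\bar m-m)R+(M-\bar M)q .$$
Written out, these are
$$m_t=i\partial_x(m_x+m^2-2|q|^2-V)-4ib|q|^2,\tag{5.4}$$
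$$q_t=i\big[q_{xx}+2\bar mq_x+(4b_x+2\bar m^2-2|q|^2-2V)q\big].\tag{5.5}$$
They hold whenever (5.3) has a nowhere vanishing solution. Conversely, if they hold, Frobenius' theorem gives a global solution of (5.3) with any prescribed value at one point.

From now on, define $m$ and $q$ for $t>0$ by $\phi_x=m\phi+q\phi^\perp$. They satisfy (5.4) and (5.5) with $V=0$. We keep $m$ and seek another pair $(\tilde q,W)$ in place of $(q,0)$. Equation (5.4) remains true if
$$W=-2D-4\int_{-\infty}^xbD\,dx',\qquad D=|\tilde q|^2-|q|^2.\tag{5.6}$$
It remains to solve (5.5) for $\tilde q$ with $V=W$.

### 5.3 Rescaling

Let $h=t\exp\int_0^xm\,dx'$, so that $|h|^2=t^2\rho/\rho(t,0)\asymp\rho$. Let $c(t)=(m_x+m^2-2|q|^2)(t,0)$. By (5.4),
$$h_t/h=1/t+i(m_x+m^2-2|q|^2-c)-4i\int_0^xb|q|^2dx' .$$
In terms of $\tilde Q=\bar h\tilde q$, equation (5.5) becomes
$$i\tilde Q_t=-\tilde Q_{xx}+\Big(\frac it-2m_x-\bar c-4\int_0^xb|q|^2dx'+2(D+W)\Big)\tilde Q .$$

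Make the pseudo-conformal change of variables
$$s=-1/t,\qquad y=x/t,\qquad\tilde P=e^{-ix^2/4t}\,\bar h\tilde q,\qquad P=e^{-ix^2/4t}\,\bar hq .$$
Then $t\downarrow0$ corresponds to $s\to-\infty$, and the equation reads
$$i\tilde P_s=-\tilde P_{yy}+(\mathcal U+E)\tilde P.\tag{5.7}$$
Here
$$\mathcal U=\frac{it}2-t^2\Big(2m_x+\bar c+4\int_0^xb|q|^2dx'\Big),\qquad\beta=8tb,\qquad\mu=\frac{t^2}{|h|^2},$$
$$Z=t^2D=\mu(|\tilde P|^2-|P|^2),\qquad E=2t^2(D+W)=-2Z-\int_{-\infty}^y\beta Z\,dy' .$$
The function $P$ solves (5.7) with $E=0$.

**Limits of the coefficients.** Put $p=1+y^2$. By (5.1),
$$|\partial_y^l(tm)|+|\partial_y^l(tq)|\le C_l\langle y\rangle^{-1-l}.$$
By (5.2), $tm\to y/p$ and $tq\to1/p$ in $C^\infty_{\rm loc}$. Consequently, as $s\to-\infty$,
$$\mathcal U\to U_*=\frac{2y^2-1}{p^2}\qquad\text{in every }C_b^k(\mathbb R),$$
and, in $C^\infty_{\rm loc}$,
$$P\to P_*=p^{-1/2},\qquad\mu\to1/p,\qquad\beta\to\beta_*=8y/p .$$
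Note that $P_*''=U_*P_*$.

**Uniform bounds.** Uniformly for $s$ near $-\infty$, and for all $l$ and $n$,
$$|\partial_y^l\beta|\le C_l\langle y\rangle^{-1},\qquad|\partial_y^l\mu|\le C_l\frac{\langle x\rangle^4}{\langle y\rangle^{2}}\le C_l\langle y\rangle^2,\qquad|\partial_y^lP|\le C_{l,n}\langle x\rangle^{-n}.\tag{5.8}$$
These follow from (5.1), $h_y=tmh$ and $\partial_y(x^2/4t)=x/2$. For the last bound, use also that $q=(\phi_1\partial_x\phi_2-\phi_2\partial_x\phi_1)/\rho$ and its derivatives decay rapidly for $|x|\ge1$. In particular, $|\partial_y^l(\mu P)|\le C_l\langle y\rangle^{-2}$.

### 5.4 A semilinear system

The function $E$ need not vanish at $y=+\infty$, so we separate out a phase. Fix a smooth real $\chi$ equal to $0$ for $y\le-1$ and to $1$ for $y\ge1$. Put
$$Ig=\int_{-\infty}^yg-\chi\int_{\mathbb R}g,\qquad\tilde P=e^{i\theta(s)\chi}P+f,\qquad\theta\in\mathbb R .$$
Then $Z=2\operatorname{Re}(e^{-i\theta\chi}\mu\bar Pf)+\mu|f|^2$. Substitution shows that (5.7) holds if
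$$\begin{aligned}
\theta_s&=\int_{\mathbb R}\beta Z,\\
if_s&=-f_{yy}+(\mathcal U+E)f-e^{i\theta\chi}\Big[\big(2Z+I(\beta Z)\big)P+i\theta(2\chi'P_y+\chi''P)-\theta^2\chi'^2P\Big].
\end{aligned}\tag{5.9}$$

For $k\ge3$, let $\Sigma^k$ be the space with norm $\|f\|_k^2=\sum_{j+l\le k}\|y^j\partial^lf\|_{L^2}^2$. This norm is equivalent to $\|f\|_{H^k}+\|y^kf\|_{L^2}$. We regard $X_k=\Sigma^k\times\mathbb R$ as a real Hilbert space, with norm also written $\|\cdot\|_k$. Functions in $C_b^k$ are multipliers of $\Sigma^k$, and
$$\|\langle y\rangle^2fg\|_k\le C_k(\|f\|_3\|g\|_k+\|f\|_k\|g\|_3),\tag{5.10}$$
$$\|\langle y\rangle^jIg\|_k\le C_k\|\langle y\rangle^{j+1}g\|_k\qquad(j=0,1).\tag{5.11}$$
For (5.10), use $\|\langle y\rangle^2f\|_\infty\le C\|f\|_3$ and apply the standard inequality $\|fg\|_{H^k}\lesssim\|f\|_\infty\|g\|_{H^k}+\|g\|_\infty\|f\|_{H^k}$ on each unit interval. For (5.11), use $(Ig)'=g-\chi'\int g$ and, on each half-line, Hardy's inequality $\|y^n\int_y^\infty g\|_{L^2(0,\infty)}\le2\|y^{n+1}g\|_{L^2(0,\infty)}$.

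With $z=(f,\theta)$, write (5.9) as $z_s=\mathcal L(s)z+\mathcal N(s,z)$. Setting $Z_0=2\operatorname{Re}(\mu\bar Pf)$, the linear part is
$$\mathcal L(s)z=\Big(if_{yy}-i\mathcal Uf+iP\big(2Z_0+I(\beta Z_0)\big)-\theta(2\chi'P_y+\chi''P),\ \ \int\beta Z_0\Big).$$
Let $\mathcal L$ be the same operator with the limiting coefficients.

The functions $\langle y\rangle^{-1}P$, $\langle y\rangle\mu P$ and $\langle y\rangle^2\beta\mu P$ converge in $C^\infty_{\rm loc}$. By (5.8), they and all their derivatives are $O(\langle y\rangle^{-1})$ uniformly in $s$. So they converge in every $C_b^k$, and (5.11) gives
$$\|\mathcal L(s)-\mathcal L\|_{X_k\to X_k}\to0\qquad(s\to-\infty).\tag{5.12}$$

Every term of $\mathcal N$ is at least quadratic in $z$ and contains no derivative of $f$. Also $E=-2Z-I(\beta Z)-\chi\int\beta Z$. Hence (5.8), (5.10) and (5.11) give, for $\|z\|_3,\|z'\|_3\le\delta\le1$ and uniformly in $s$,
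$$\|\mathcal N(s,z)\|_k\le C_k\|z\|_3\|z\|_k,\qquad\|\mathcal N(s,z)-\mathcal N(s,z')\|_3\le C\delta\|z-z'\|_3.\tag{5.13}$$

### 5.5 The instability

**Lemma 6.** *The operator $\mathcal L$ has an eigenvalue $\sigma>0$ with an eigenvector $(f,\theta)$ for which $f$ is Schwartz.*

*Proof.* Put $L_-=-\partial^2+p^{-2}$ and $L_+=L_--4p^{-2}$. Then $D(L_-^{j/2})=H^j$ for all $j\geq 0$. Consider, on $H^4$,
$$S=L_-^{1/2}L_+L_-^{1/2}=L_-^2-4L_-^{1/2}p^{-2}L_-^{1/2}.$$
The last term is symmetric, and it is compact from $H^4$ to $L^2$ because $p^{-2}:H^3\to H^1$ is compact. So $S$ is self-adjoint and bounded below, with essential spectrum in $[0,\infty)$.

For $v=e^{-\varepsilon y^2}$ with small $\varepsilon>0$,
$$\langle v,L_+v\rangle=\int\big(v'^2-3p^{-2}v^2\big)<0.$$
Since $L_-$ is injective, $L_-^{1/2}H^4$ is dense in $H^1$. So the quadratic form of $S$ takes a negative value, and $Sg=-\sigma^2g$ for some $\sigma>0$ and real $g\ne0$. Bootstrapping gives $g\in\bigcap_kH^k$.

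Put $\zeta=L_+L_-^{1/2}g$. Then $L_-^{1/2}\zeta=-\sigma^2g$, so $\zeta\neq0$ and $L_+L_-\zeta=-\sigma^2\zeta$. This equation has the form $(\partial^4+\sigma^2)\zeta=\sum_{j\le2}a_j\partial^j\zeta$, where the $a_j$ and their derivatives are $O(\langle y\rangle^{-4})$. The Fourier multiplier $(\partial^4+\sigma^2)^{-1}$ preserves polynomially weighted Sobolev spaces. By iteration, $\zeta$ is Schwartz.

Let $\Delta_p=p^{-1}\partial\,p\,\partial$. Since $L_-=-p^{1/2}\Delta_p\,p^{-1/2}$, the functions $\xi=p^{-1/2}\zeta$ and $\eta=\Delta_p\xi$ satisfy
$$(p\eta')'+4\eta/p=-\sigma^2p\,\xi.\tag{5.14}$$
Define
$$v_1=p\xi',\qquad v_2=-\sigma\int_{-\infty}^yp\,\xi,\qquad v=v_1+iv_2,\qquad\theta=v_2(+\infty),\qquad f=P_*(v-i\theta\chi).$$
Then $f$ is Schwartz and nonzero.

For the limiting coefficients, $Z_0=2v_1/p^2$. So $E_0=-2Z_0-\int_{-\infty}^y\beta_*Z_0$ satisfies $E_0'=-4v_1'/p^2=-4\eta/p$. Using the identity
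$$(-\partial^2+U_*)(P_*v)=-P_*\,p\,(v'/p)',$$
the equation $\mathcal L(f,\theta)=\sigma(f,\theta)$ is equivalent to
$$i\sigma v=-p(v'/p)'+E_0,\qquad\sigma\theta=-E_0(+\infty).$$
The imaginary part of the first equation holds by the definition of $v_1$ and $v_2$. Its real part is $-\sigma v_2=-p\eta'+E_0$. This holds at $y=-\infty$, and its derivative is (5.14), so it holds everywhere. Letting $y\to+\infty$ in it gives the second equation. ∎

**Lemma 7.** *There are $\gamma>0$ and a nonzero finite-rank projection $\Pi$ on $X_3$, commuting with $e^{s\mathcal L}$ and with range in $\bigcap_kX_k$, such that for each $k\ge3$ and some $\varepsilon_k>0$,*
$$\|e^{s\mathcal L}(1-\Pi)\|_{X_k\to X_k}\le C_ke^{(\gamma-\varepsilon_k)s}\quad(s\ge0),\qquad\|e^{s\mathcal L}\Pi\|_{X_3\to X_k}\le C_ke^{(\gamma+\varepsilon_k)s}\quad(s\le0).$$

*Proof.* Write $\mathcal L=\mathcal L_0+\mathcal K$ with $\mathcal L_0(f,\theta)=(if'',0)$. The group $e^{s\mathcal L_0}$ has norm $O(\langle s\rangle^k)$ on $X_k$, and
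$$\|\mathcal K(f,\theta)\|_k\le C_k\big(\|\langle y\rangle^{-1}f\|_k+|\theta|\big).$$
So $\mathcal L$ generates a group on each $X_k$. We claim that
$$e^{\mathcal L}-e^{\mathcal L_0}=\int_0^1e^{(1-s)\mathcal L}\mathcal Ke^{s\mathcal L_0}ds$$
is compact. It suffices to show that $\int_0^1\|\langle y\rangle^{-1}e^{is\partial^2}f_n\|_k\,ds\to0$ whenever $f_n\rightharpoonup0$ in $\Sigma^k$.

The region $|y|>R$ contributes $O(1/R)$. On bounded regions, $e^{is\partial^2}f_n$ tends to zero in $L^2_sL^2_y$, because $\Sigma^k\subset L^2$ is compact. It is also bounded in $L^2(0,1;H^{k+1/2}_{\rm loc})$, by the local smoothing estimate for $H^k$ data [12]. Interpolation proves the claim.

Now complexify $X_k$. The spectrum of $e^{\mathcal L_0}$ lies on the unit circle. By the analytic Fredholm theorem, the spectrum of $e^{\mathcal L}$ outside the closed unit disc consists of isolated eigenvalues of finite algebraic multiplicity.

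Choose $\gamma\in(0,\sigma)$ so that the circle of radius $e^\gamma$ avoids these countably many eigenvalues for all $k$. Let $\Pi$ be the Riesz projection for the spectrum outside this circle. It is real and of finite rank, and it is nonzero by Lemma 6.

On the circle, the resolvent on $X_k$ is the restriction of the resolvent on $X_3$, so the same is true of $\Pi$. The subspace $\Pi X_k$ is dense in the finite-dimensional space $\Pi X_3$, so the two coincide. The bounds follow from the spectral radius formula. ∎

### 5.6 Solutions that decay as $s\to-\infty$

Put $\mathcal F(s,z)=(\mathcal L(s)-\mathcal L)z+\mathcal N(s,z)$. For $z_*\in\operatorname{Ran}\Pi$ and $s\le s_0$, consider the Lyapunov–Perron equation
$$z(s)=e^{(s-s_0)\mathcal L}z_*+\int_{-\infty}^se^{(s-s')\mathcal L}(1-\Pi)\mathcal F(s',z(s'))\,ds'-\int_s^{s_0}e^{(s-s')\mathcal L}\Pi\mathcal F(s',z(s'))\,ds' .$$
Take $\delta$ small and $s_0$ very negative. By (5.12), (5.13) and Lemma 7, for every sufficiently small $z_*$ the right side is a contraction on the set of continuous $z$ with
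$$\sup_{s\le s_0}e^{-\gamma(s-s_0)}\|z(s)\|_3\le\delta .$$
Its fixed point is a mild solution of (5.9), and $\Pi z(s_0)=z_*$.

**Higher regularity.** Fix $k$. Let $z_n$ be the Picard iterates starting from $0$, and put $\nu_n(s)=e^{-\gamma(s-s_0)}\|z_n(s)\|_k$. By (5.12) and (5.13),
$$\|\mathcal F(s,z_n)\|_k\le\omega_k(s)\|z_n\|_k,$$
where $\omega_k$ is bounded, independent of $n$, and tends to $0$ at $-\infty$. The terms in the range of $\Pi$ are controlled by the $X_3$ norm. Thus
$$\nu_{n+1}(s)\le C_k+C_k\int_{-\infty}^se^{-\varepsilon_k(s-s')}\omega_k(s')\nu_n(s')\,ds' .$$
Choose $s_1\le s_0$ with $C_k\omega_k\le\varepsilon_k/2$ on $(-\infty,s_1]$, and put $C'=C_k\sup\omega_k$. Induction on $n$ gives $\nu_n(s)\le2C_ke^{C'(s-s_1)_+}$. Passing to the limit,
$$\|z(s)\|_k\le C_k'e^{\gamma s}\qquad\text{for all }k\text{ and all }s\le s_0 .$$
By interpolation $z$ is continuous in every $X_k$, so it is a classical solution.

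All derivatives of $\phi$ are bounded, and $1/\rho\le Cs^2\langle y\rangle^2$. Hence each $(s,y)$-derivative of $\mathcal U$, $\beta$, $\mu$ and $P$ is bounded by a polynomial in $|s|+|y|$. Differentiating (5.9) repeatedly shows that $z$ is smooth and that, for all $j,l,n$,
$$|\partial_s^j\theta|+\langle y\rangle^n\big(|\partial_s^j\partial_y^lf|+|\partial_s^j\partial_y^lZ|\big)\le C_{j,l,n}\,e^{\gamma s/2}.\tag{5.15}$$

### 5.7 Conclusion

Let $T=-1/s_0$. On $(0,T]\times\mathbb R$ define $\tilde q=e^{ix^2/4t}\tilde P/\bar h$, and define $W$ by (5.6), that is,
$$W=-s^2\Big(2Z+\frac12\int_{-\infty}^y\beta Z\,dy'\Big).$$

**The potential is smooth.** We have $\partial_x=-s\partial_y$ and $\partial_t=s^2\partial_s+sy\partial_y$, and every $y$-derivative of $W$ decays rapidly in $y$. So (5.15) shows that $W$ and all its $(t,x)$-derivatives are $O(e^{-\gamma/(4t)})$, uniformly in $x$. Extended by zero to $t\le0$, $W$ is smooth and bounded with all its derivatives.

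**The density is unchanged.** The triple $(m,\tilde q,W)$ satisfies (5.4) and (5.5). Let $\psi$ solve the corresponding system (5.3), whose coefficients we call $\tilde M,\tilde R$, with $|\psi|=|\phi|$ at one point. Since $\operatorname{Re}\tilde M=\operatorname{Re}M$, both $|\psi|^2$ and $|\phi|^2$ solve
$$w_x=2bw,\qquad w_t=2(\operatorname{Re}M)w.$$
Hence $|\psi|^2=\rho$ everywhere.

**The initial state is unchanged.** There is a unique smooth $G(t,x)\in SU(2)$ with $G\phi=\psi$. From (5.3),
$$G_x\phi=(\tilde q-q)\psi^\perp,\qquad G_t\phi=(\tilde M-M)\psi+(\tilde R-R)\psi^\perp.$$
The matrices $G_x$ and $G_t$ commute with $\perp$, so
$$\|G_x\|=|\tilde q-q|,\qquad\|G_t\|\le|D+W|+|(\partial_x+2b)(\tilde q-q)| .$$
By (5.15), both tend to zero as $t\downarrow0$, locally uniformly in $x$. Therefore $G$ converges locally uniformly to a constant $G_0\in SU(2)$.

Replace $\psi$ by $G_0^{-1}\psi$, which solves the same system. Then $\psi(t)\to\phi(0)$ pointwise. The convergence also holds in $L^2$, because $|\psi|=|\phi|\le C\langle x\rangle^{-1}$. Extended by $\phi$ for $t\le0$, $\psi$ is thus the unique $L^2$ solution of
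$$i\psi_t=-\psi_{xx}+W\psi,\qquad\psi(0)=\phi(0).$$

**The potentials are distinct.** Since $W(t,-\infty)=0$, the derivative $W_x$ determines $W$. In turn $W$ determines $\psi$, and hence $\tilde q$, $\tilde P$ and $Z$. These determine $\theta=\int_{-\infty}^s\int\beta Z$, then $f$, and finally $z_*=\Pi z(s_0)$. So different small $z_*\in\operatorname{Ran}\Pi$ give different $W_x$. The choice $z_*=0$ gives $W=0$.

**Two fermions.** The components $\psi_1,\psi_2$ are orthogonal and have norm $\|\phi_1(0)\|$ at $t=0$, and hence at all times. Their normalized Slater determinant solves the two-particle equation with potential $W$. Its density is $\rho/\|\phi_1(0)\|^2$, independently of $z_*$. By (5.1), this vanishes only at $(t,x)=(0,0)$. This proves the one-dimensional statement.

In three dimensions, use the potential $W(t,x^{(1)})$ and multiply both orbitals by the same normalized, freely evolving Gaussian in $(x^{(2)},x^{(3)})$. This Gaussian never vanishes, and Theorem 3 follows. ∎
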